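\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\title{Amenable groups of surface diffeomorphisms with (pseudo)-Anosov elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\fix}{Fix}
\DeclareMathOperator{\diff}{Diff}
\DeclareMathOperator{\aff}{Aff}
\DeclareMathOperator{\id}{Id}

\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}

\begin{document}
\maketitle

\begin{abstract}
We study groups acting on a closed surface of genus $g\geq 1$ that contain a (pseudo)-Anosov element. We show that an amenable group of $C^{1+\alpha}$ diffeomorphisms of the torus containing an Anosov map is topologically conjugate to a group of affine maps, and hence virtually metabelian. In higher genus, with differentiability measured in the flat structure of the pseudo-Anosov map, such a group is virtually cyclic. We also show that conservative groups of homeomorphisms with a (pseudo)-Anosov element satisfy the Tits alternative. The main tool is a non-amenability criterion for groups of diffeomorphisms of the line, built on the recent proof that Thompson's group $F$ is not amenable.
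\end{abstract}

\section{Introduction}

The centralizer of a (pseudo)-Anosov homeomorphism is virtually cyclic \cite{mc}, so $\Z^2$ cannot act faithfully on a surface with such an element. It is natural to ask which groups can. The problem has been studied for particular families of solvable groups. Alonso, Guelman and Xavier \cite{agx} considered the relation $hfh^{-1}=f^n$ with $h$ (pseudo)-Anosov. They excluded faithful actions when the stretch factor exceeds $n$, and also on the torus when $f$ preserves area. Guelman and Liousse \cite{gl} excluded them on the torus when $f$ is $C^1$. Hurtado and Xue \cite{hx} treated the polycyclic groups $\Z\ltimes_B\Z^2$ with $B$ hyperbolic: a $C^r$ action on $\T^2$, $r>2$, in which the generator of $\Z$ is Anosov is topologically conjugate to an affine action, up to finite index.

For general groups there is a dichotomy, proved in \cite{hx} for torus diffeomorphisms and by Bowden, Hensel and Webb \cite{bhw} for surface homeomorphisms. Either the group contains a non-abelian free group, or it virtually preserves one of the two invariant foliations. This does not describe the groups that preserve a foliation. They act on the leaves, and groups acting on lines can be far from solvable without containing free subgroups. Thompson's group $F$ is an example, and it acts smoothly \cite{gs}.

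Our main result covers all amenable groups at once. We write $\diff^{1+}(\T^2)$ for the group of diffeomorphisms with H\"older continuous derivative. If $h$ is a pseudo-Anosov homeomorphism of a surface $S$ of higher genus, $\diff^{1+}(S,h)$ is the analogous group for the flat structure of $h$ (see Section \ref{pa}).

\begin{teo}\label{main}
\begin{enumerate}
\item Let $G$ be an amenable subgroup of $\diff^{1+}(\T^2)$ containing an Anosov diffeomorphism. Then $G$ is topologically conjugate to a group of affine maps, and it is virtually metabelian.
\item Let $h$ be a pseudo-Anosov homeomorphism of a closed surface $S$ of genus $g\geq2$. Then every amenable subgroup of $\diff^{1+}(S,h)$ containing $h$ is virtually cyclic.
\end{enumerate}
\end{teo}

The group is not assumed to be solvable, finitely generated or area preserving. For conservative actions we need no differentiability, and we obtain the Tits alternative in its classical form.

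\begin{teo}\label{cons}
Let $G$ be a group of homeomorphisms of a closed surface $S$ containing a (pseudo)-Anosov homeomorphism. Suppose that each element of $G$ isotopic to the identity preserves a probability measure of full support, which may depend on the element. If $G$ has no non-abelian free subgroup, then either $G$ is virtually cyclic, or $S=\T^2$ and $G$ is virtually metabelian and topologically conjugate to a group of affine maps.
\end{teo}

In particular, the conservative theorem of \cite{agx} holds in every genus, whatever the stretch factor (Corollary \ref{bs}).

Theorem \ref{main} rests on a statement in dimension one. Let $0<\alpha\leq1$, and let $\diff^{1+\alpha}_+(\R)$ be the group of increasing $C^1$ diffeomorphisms of the line with locally $\alpha$-H\"older derivative. For a compact interval $I$, the \emph{distortion} of $\gamma$ on $I$ is
\[
\delta(\gamma,I)=|I|^\alpha\sup_{x\neq y\in I}\frac{|\log\gamma'(x)-\log\gamma'(y)|}{|x-y|^\alpha}.
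\]
An increasing affine map $A$ is a \emph{limit} of a subgroup $\Gamma$ if there are $\gamma_n\in\Gamma$ such that, on every compact interval $I$, $\gamma_n\to A$ uniformly and $\delta(\gamma_n,I)\to0$. The limits of $\Gamma$ form a closed subgroup of $\aff_+(\R)$.

\begin{teo}\label{line}
Let $\Gamma$ be an amenable subgroup of $\diff^{1+\alpha}_+(\R)$. If the limits of $\Gamma$ include all the translations and a map of slope different from $1$, then every element of $\Gamma$ is affine.
\end{teo}

The proof of Theorem \ref{line} borrows its central device from OpenAI's proof that $F$ is not amenable \cite{oai} (see also \cite{kl,ju}). There, intervals are colored recursively by vectors of a Hilbert ball, using a Lipschitz map with no approximate fixed points. That argument uses the fact that $F$ moves pairs of dyadic intervals by exactly affine maps, and our groups need not contain any element that is affine on an interval. We replace dyadic subintervals by random ones, which makes the coloring stable under small distortion. The missing transitivity on pairs is then recovered from a single non-affine element. Non-amenability without free subgroups was obtained earlier for piecewise projective groups by Monod \cite{mo}, by a different method.

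The link with surfaces is the displacement of points along unstable leaves. If some element has a displacement that changes sign, we magnify it with $h$ and find enough affine limits on a generic leaf to apply Theorem \ref{line}. This is in the spirit of the flows that Nakai \cite{na} and Rebelo \cite{re} found in closures of groups. If no displacement changes sign, the group is ordered, and we compare the rate at which $h$ expands the order with the stretch factor. This comparison extends the one between $n$ and $\lambda$ in \cite{agx}.

Some questions are left open. Our proof of Theorem \ref{main} does not produce free subgroups. For $C^\infty$ groups, can amenability be weakened to the absence of free subgroups? Is every amenable group of \emph{homeomorphisms} with a (pseudo)-Anosov element virtually metabelian?

\section{Preliminaries}

\subsection{(Pseudo)-Anosov homeomorphisms}\label{pa}

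Throughout, $S$ is a closed connected oriented surface of genus $g\geq1$, and $h$ is a (pseudo)-Anosov homeomorphism with stretch factor $\lambda>1$. Thus $S$ has a flat structure with a finite set $\Sigma$ of cone points, of angles $k\pi$ with $k\geq3$. In the flat charts, $h(u,s)=(\pm\lambda u,\pm\lambda^{-1}s)$. The horizontal and vertical lines form the unstable and stable foliations $\F^u$ and $\F^s$.

The set $\Sigma$ is empty exactly when $S=\T^2$, and in that case we take $h$ to be linear in the flat coordinates. Every Anosov diffeomorphism of $\T^2$ has such coordinates, after a topological conjugacy \cite{fr}.

A leaf is \emph{regular} if it does not meet $\Sigma$, and a point is \emph{regular} if its unstable leaf is. Regular points form a residual set. We write $[x,y]$ for the unstable segment from $x$ to $y$. A \emph{box} is a closed flat rectangle in $S\setminus\Sigma$, and its \emph{plaques} are its maximal horizontal and vertical segments. The following facts are standard \cite{fm}.

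\begin{lema}\label{pap}
\begin{enumerate}
\item No leaf is closed, and no leaf segment joins two points of $\Sigma$.
\item Given a box, every sufficiently long unstable (resp. stable) segment in $S\setminus\Sigma$ contains an unstable (resp. stable) plaque of that box.
\item The map $h$ has a dense forward orbit.
\item The foliations are uniquely ergodic, and the mapping classes that preserve the class of one of them form a virtually cyclic group (see also \cite{mc}).
\end{enumerate}
\end{lema}

For $g\geq2$, a homeomorphism $f$ belongs to $\diff^{1+}(S,h)$ if it preserves $\Sigma$, is a $C^1$ diffeomorphism of $S\setminus\Sigma$, and satisfies the following for some $C,\alpha>0$. The derivative of $f$ and its inverse are bounded in the flat charts. Along a path of length $\ell$ in $S\setminus\Sigma$, the derivative, read in charts continued along the path and its image, varies by at most $C\ell^\alpha$. These maps form a group, which contains $h$ and every smooth diffeomorphism supported away from $\Sigma$.

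We will use the dichotomy mentioned in the introduction in the following form.

\begin{teo}[Theorems 1.1 and 1.4 in \cite{bhw}]\label{bhw}
Let $G$ be a group of orientation preserving homeomorphisms of $S$ containing $h$. If $G$ has no non-abelian free subgroup, then a subgroup of index at most two preserves $\F^u$ or $\F^s$.
\end{teo}

Indeed, a subgroup of index at most two fixes one of the two boundary points of the fine curve graph that are fixed by $h$. Theorem 1.1 of \cite{bhw} identifies the stabilizer of that point with the stabilizer of the corresponding foliation.

\subsection{Affine structures on unstable leaves}\label{af}

Here $h$ is either a $C^{1+\alpha}$ Anosov diffeomorphism of $\T^2$ or a pseudo-Anosov map in genus $g\geq2$. We assume that $\F^u$ is oriented and that $h$ preserves its orientation. \emph{Arc length} on unstable leaves refers to a smooth metric in the first case, and to the flat metric in the second. Let $\mu_n(x)$ be the derivative of $h^n$ along the leaf at $x$. It tends to infinity uniformly as $n\to\infty$.

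\begin{lema}\label{smooth}
\begin{enumerate}
\item On a regular unstable segment of length $\ell\leq1$, the logarithm of the derivative of $h^{-k}$, $k\geq0$, varies by at most $C\ell^\alpha$.
\item Each regular point $x$ has an increasing parametrization $\xi_x:\R\to\F^u(x)$ with $\xi_x(0)=x$ and unit speed at $0$, such that $h^n\xi_x(t)=\xi_{h^nx}(\mu_n(x)t)$. Two such parametrizations of one leaf differ by an affine map. On bounded intervals they are uniformly $C^{1+\alpha}$, and on the torus they depend continuously on $x$ in the $C^1$ topology.
\item For every non-empty open set $V$ there is $\beta>0$ with the following property. If $I$ is a regular unstable segment and $n_0\geq0$, the set of $z\in I$ with $h^kz\notin V$ for all $n_0\leq k\leq n$ has length $O(e^{-\beta n})$.
\end{enumerate}
\end{lema}

These facts are also classical. For $g\geq2$, item 1 is trivial and $\xi_x$ is the parametrization by arc length. On the torus, item 1 is bounded distortion, and
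\[
\xi_x^{-1}(y)=\int_x^y\prod_{j\geq1}\frac{\mu_1(h^{-j}x)}{\mu_1(h^{-j}z)}\,dz
\]
is the non-stationary linearization of \cite{kale}. Item 3 follows from item 1 and Lemma \ref{pap} item 2: after a fixed number of iterates, a fixed proportion of each surviving segment falls into $V$.

\subsection{A map without approximate fixed points}

\begin{teo}[\cite{bs}]\label{besz}
Let $\mathcal B$ be the closed unit ball of an infinite dimensional separable real Hilbert space. There are $M\geq1$, $\epsilon_0>0$ and an $M$-Lipschitz map $\Phi:\mathcal B\to\mathcal B$ such that $\|\Phi(v)-v\|\geq\epsilon_0$ for all $v\in\mathcal B$.
\end{teo}

\section{Examples}

\noindent\emph{Example 1.} A hyperbolic automorphism $h$ of $\T^2$ and any set of translations generate a metabelian group of area preserving diffeomorphisms. So the affine alternative in our theorems does occur.

\medskip
\noindent\emph{Example 2.} Let $e$ be a unit unstable eigenvector of $h$, and let $f(x)=x+\psi(x)e$, where $\psi$ is smooth, non-constant and $C^1$-small. The group $\langle f,h\rangle$ preserves $\F^u$, so Theorem \ref{bhw} says nothing about it. If $\psi(0)=0$ it also has a global fixed point, and hence an invariant measure. Proposition \ref{const} shows that it is nevertheless non-amenable, for every such $\psi$.

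\medskip
\noindent\emph{Example 3.} In Section 3 of \cite{agx}, a fixed point of a (pseudo)-Anosov map is blown up to a disk carrying a faithful action of $BS(1,n)$. This gives solvable groups of homeomorphisms, not virtually cyclic, with an element that is only \emph{isotopic} to a pseudo-Anosov map. We therefore always work with genuine (pseudo)-Anosov elements.

\section{Amenable groups of diffeomorphisms of the line}

In this section we prove Theorem \ref{line}. Assume that $\Gamma$ satisfies its hypotheses and contains a non-affine element $k$. Passing to a subgroup with the same limits, we may take $\Gamma$ countable. Intervals are compact and non-degenerate.

Fix $0<r\leq1/4$ with $M(2r)^\alpha\leq1/2$. We will let $r\to0$ at the end, and \emph{no constant called $C$, or implied by $O(\cdot)$, depends on $r$}.

For $I=[x,x+\ell]$, let $\pi_I$ be the law of the random subinterval
\[
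[\,x+\ell\xi,\ x+\ell(\xi+r\zeta)\,],
\]
where $(\xi,\zeta)$ is uniform in $[0,1/2]\times[1,2]$. The family $(\pi_I)$ is equivariant under $\aff_+(\R)$. Norms of measures are total variation norms.

\begin{lema}\label{tv}
There is $C_0$ such that:
\begin{enumerate}
\item $\|\gamma_*\pi_I-\pi_{\gamma I}\|\leq C_0\,\delta(\gamma,I)$ for all $\gamma\in\diff^{1+\alpha}_+(\R)$;
\item $\|\pi_I-\pi_{I'}\|\leq C_0\epsilon$ if the endpoints of $I'$ are within $\epsilon|I|$ of those of $I$.
\end{enumerate}
\end{lema}

\begin{proof}
For item 1 we may assume that $I=\gamma I=[0,1]$ and $\delta=\delta(\gamma,I)\leq1$. Then $|\log\gamma'|\leq\delta$ on $I$. The action of $\gamma$ on subintervals is
\[
(\xi,\zeta)\mapsto\Big(\gamma(\xi),\ \frac{\gamma(\xi+r\zeta)-\gamma(\xi)}{r}\Big).
\]
This map moves points by $O(\delta)$ and has Jacobian $\gamma'(\xi)\gamma'(\xi+r\zeta)=1+O(\delta)$. So it changes the uniform measure on the rectangle by $O(\delta)$. For item 2, the change of coordinates between $I$ and $I'$ is an affine map of $(\xi,\zeta)$ that is $O(\epsilon)$-close to the identity.
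\end{proof}

Given $\theta>0$ and $g\in\Gamma$, define vectors $p_g(I),q_g(I)\in\mathcal B$ by
\begin{equation}\label{rec}
q_g(I)=\int p_g(J)\,d\pi_I(J),\qquad
p_g(I)=\begin{cases}0&\text{if }|g^{-1}I|<\theta,\\ \Phi(q_g(I))&\text{otherwise.}\end{cases}
\end{equation}
Each step at least halves the length, and $g^{-1}$ is uniformly continuous on compact sets. So the recursion terminates, and it defines Borel functions of $I$.

\begin{lema}\label{equiv}
For all $\theta$, $I$ and $g,\gamma\in\Gamma$, we have $\|p_{\gamma g}(\gamma I)-p_g(I)\|\leq2MC_0\,\delta(\gamma,I)$.
\end{lema}

\begin{proof}
Call the left side $e(I)$. Since $(\gamma g)^{-1}\gamma I=g^{-1}I$, both vectors are given by the same case of (\ref{rec}). In the first case $e(I)=0$. In the second, Lemma \ref{tv} gives
\[
e(I)\leq M\Big(C_0\,\delta(\gamma,I)+\int e(J)\,d\pi_I(J)\Big).
\]
For $J$ in the support of $\pi_I$ we have $\delta(\gamma,J)\leq(2r)^\alpha\delta(\gamma,I)\leq\delta(\gamma,I)/(2M)$. The lemma follows by induction on the depth of the recursion.
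\end{proof}

Take finite sets $A_n\subset\Gamma$ with $|\gamma A_n\triangle A_n|/|A_n|\to0$ for every $\gamma$. Choose $\theta_n>0$ so small that $|g^{-1}I|\geq\theta_n$ whenever $g\in A_n$, $I\subset[-n,n]$ and $|I|\geq1/n$. Let $\mathbb E_n$ denote the average over $g\in A_n$, with $\theta=\theta_n$ in (\ref{rec}).

On any compact set of intervals, $p_g=\Phi\circ q_g$ for all $g\in A_n$ once $n$ is large. By Lemma \ref{tv} item 2, these functions are equicontinuous. After passing to a subsequence,
\[
K(I,J)=\lim_n\mathbb E_n\langle p_g(I),p_g(J)\rangle
\]
exists, locally uniformly. The kernel $K$ is symmetric and bounded by $1$. Lemma \ref{tv} item 2 gives
\begin{equation}\label{k1}
|K(I',J)-K(I,J)|\leq C\epsilon
\end{equation}
when the endpoints of $I'$ are within $\epsilon|I|$ of those of $I$. Lemma \ref{equiv} and the choice of $A_n$ give
\begin{equation}\label{k2}
|K(\gamma I,\gamma J)-K(I,J)|\leq C\big(\delta(\gamma,I)+\delta(\gamma,J)\big)\qquad(\gamma\in\Gamma).
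\end{equation}

\begin{lema}\label{affinv}
The kernel $K$ is invariant under $\aff_+(\R)$.
\end{lema}

\begin{proof}
By (\ref{k1}) and (\ref{k2}), it is invariant under the limits of $\Gamma$. For some $a<1$ and all $x$ and $n$, these include
\[
E_n(t)=x+a^nt\qquad\text{and}\qquad \widehat E_n(t)=k(x)+a^nt.
\]
The distortion of $k$ on $E_nI$ tends to zero, and $\widehat E_n^{-1}kE_n$ converges to $t\mapsto k'(x)t$. Therefore $K(k'(x)I,k'(x)J)=K(I,J)$. Since $k'$ is continuous and non-constant, its values generate the multiplicative group $(0,\infty)$.
\end{proof}

For $x<y$ put
\[
Q(x,y)=\frac{k(y)-k(x)}{y-x},\qquad w(x,y)=\Big(\log\frac{k'(x)}{Q(x,y)},\ \log\frac{k'(y)}{Q(x,y)}\Big).
\]
Let $\Lambda$ be the subgroup of $\R^2$ generated by the vectors $w(x,y)$.

\begin{lema}\label{dense}
The group $\Lambda$ is dense in $\R^2$.
\end{lema}

\begin{proof}
The vectors $w(x,y)$ form a connected set with $0$ in its closure. So $\overline\Lambda$ is a linear subspace. If it is proper, there is $(a,b)\neq(0,0)$ with
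\[
a\log k'(x)+b\log k'(y)=(a+b)\log Q(x,y)\qquad\text{for all }x<y.
\]
If $a+b=0$, then $k'$ is constant. Otherwise normalize $a+b=1$. If $a=0$, then $Q(x,y)=k'(y)$ for all $x<y$, so $k$ is affine. The case $b=0$ is symmetric.

If $ab\neq0$, the identity shows that $k'$ is $C^1$. Expanding to first order in $y-x$ gives $(b-\frac12)k''=0$. So $k$ is affine or $a=b=\frac12$. In the latter case $Q(x,y)^2=k'(x)k'(y)$, so $k$ preserves cross ratios. A M\"obius map that is a homeomorphism of $\R$ is affine. Every case contradicts the choice of $k$.
\end{proof}

\begin{lema}\label{far}
There is a number $c$, possibly depending on $r$, such that
\[
|K(I,J)-c|\leq C\Big(\frac{\max(|I|,|J|)}{d}\Big)^{\alpha}
\]
whenever the left endpoints of $I$ and $J$ are at distance $d>0$.
\end{lema}

\begin{proof}
For $z=(z_1,z_2)$ put $H(z)=K([0,e^{z_1}],[1,1+e^{z_2}])$ and $m(z)=\max(z_1,z_2)$. By (\ref{k1}), $H$ is Lipschitz on $\R^2$.

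Fix $x<y$. Apply (\ref{k2}) to $k$ and the intervals $[x,x+(y-x)e^{z_1}]$ and $[y,y+(y-x)e^{z_2}]$, with $m(z)\leq0$. The distortions are $O(e^{\alpha m(z)})$. Up to an affine map, the image pair has parameter $z+w(x,y)+O(e^{\alpha m(z)})$. By Lemma \ref{affinv}, for $w=w(x,y)$,
\begin{equation}\label{shift}
|H(z+w)-H(z)|\leq C_we^{\alpha m(z)}.
\end{equation}
As $H$ is bounded, this holds for all $z$. The vectors $w$ that satisfy such an estimate form a group, so (\ref{shift}) holds for every $w\in\Lambda$.

Choose $w_0\in\Lambda$ with both coordinates at most $-1$. Summing (\ref{shift}), we see that $H_\infty(z)=\lim_nH(z+nw_0)$ exists and that $|H_\infty(z)-H(z)|\leq Ce^{\alpha m(z)}$. The function $H_\infty$ is Lipschitz, and it is $\Lambda$-invariant by (\ref{shift}). By Lemma \ref{dense} it is a constant $c$. Lemma \ref{affinv} and the symmetry of $K$ finish the proof.
\end{proof}

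We can now prove Theorem \ref{line}.

\begin{proof}
Let $I_1\subset I_2$ be intervals, possibly equal, and draw $J_1,J_2$ independently from $\pi_{I_1},\pi_{I_2}$. Both have length at most $2r|I_2|$. Outside an event of probability at most $4\sqrt r$, their left endpoints are at least $\sqrt r\,|I_2|$ apart. By Lemma \ref{far},
\[
\lim_n\mathbb E_n\langle q_g(I_1),q_g(I_2)\rangle=\iint K\,d\pi_{I_1}d\pi_{I_2}=c+O(r^{\alpha/2}).
\]
Let $I=[0,1]$ and $J\subset I$. Applying this to the pairs $(I,I)$, $(J,I)$ and $(J,J)$ gives
\[
\lim_n\mathbb E_n\|q_g(I)-q_g(J)\|^2=O(r^{\alpha/2}),
\]
uniformly in $J$. On the other hand, $q_g(I)=\int\Phi(q_g(J))\,d\pi_I(J)$ for large $n$ and all $g\in A_n$. Hence
\[
\epsilon_0^2\leq\|\Phi(q_g(I))-q_g(I)\|^2\leq M^2\int\|q_g(I)-q_g(J)\|^2\,d\pi_I(J).
\]
Averaging and letting $n\to\infty$, we obtain $\epsilon_0^2=O(r^{\alpha/2})$. This is false for small $r$.
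\end{proof}

\section{Actions with (pseudo)-Anosov elements}\label{act}

Suppose first that $\F^u$ is oriented and that $h$ preserves its orientation. We call a homeomorphism $f$ \emph{leafwise} if it fixes $\Sigma$ pointwise and there is a continuous function $\psi_f:S\to\R$, vanishing on $\Sigma$, with the following property. For $x\notin\Sigma$, the point $f(x)$ is obtained by moving $x$ a signed flat distance $\psi_f(x)$ along $\F^u$, without meeting $\Sigma$.

We call $\psi_f$ the \emph{displacement} of $f$. Leafwise homeomorphisms form a group, they are increasing on each regular leaf, and
\begin{equation}\label{coc}
\psi_{ab}=\psi_a\circ b+\psi_b,\qquad \psi_{h^{-1}ah}=\lambda^{-1}\psi_a\circ h .
\end{equation}

Now let $G$ be any group of homeomorphisms of $S$ that contains $h$ and has no non-abelian free subgroup. We may replace $h$ by a positive or negative power. By Theorem \ref{bhw} and Lemma \ref{pap} item 4, $G$ then has a finite index subgroup
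\[
G_1=N\rtimes\langle h\rangle ,
\]
where the elements of $N$ are isotopic to the identity and preserve $\F^u$. We define a subgroup $N_0\subset N$, normalized by $h$, as follows.

\medskip
\noindent\emph{The case $g\geq2$.} Let $f\in N$, and let $\tilde f$ be its lift to the universal cover that commutes with the deck group. It fixes the circle at infinity. A regular leaf upstairs is determined by its endpoints, so it is preserved by $\tilde f$. By continuity, so is each singular leaf. Such a leaf contains exactly one cone point, which is therefore fixed, and each of its prongs is preserved because its endpoint is. The length of $[x,fx]$ is the flat distance from $\tilde x$ to $\tilde f\tilde x$, so it is continuous in $x$. If $\F^u$ is orientable, this says that $f$ is leafwise.

If $\F^u$ is not orientable, we pass to the orientation double cover, as in \cite{agx}. Lifting the segments $[x,fx]$ embeds $N$ in the group of leafwise homeomorphisms of the cover. This embedding is equivariant for a lift of $h$, which is again pseudo-Anosov. It respects the class $\diff^{1+}$, and also the property of preserving a probability measure of full support. In both cases we set $N_0=N$, and we work on the cover when necessary.

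\medskip
\noindent\emph{The case $S=\T^2$.} We may assume that $h(u,s)=(\lambda u,\lambda^{-1}s)$. A lift of $f\in N$ induces a homeomorphism of the $s$-axis that commutes with a dense group of translations. So it has the form
\begin{equation}\label{tor}
\tilde f(u,s)=(u+\psi(u,s),\ s+\sigma),
\end{equation}
where $\psi$ is continuous and periodic. The class of $\sigma$ modulo the $s$-coordinates of the lattice defines a homomorphism on $N$. Its kernel $N_0$ consists of leafwise homeomorphisms.

\begin{prop}\label{red}
Suppose that every element of $N_0$ has constant displacement. If $g\geq2$, then $G$ is virtually cyclic. If $S=\T^2$, then $G$ is virtually metabelian and affine in the flat coordinates.
\end{prop}

\begin{proof}
If $g\geq2$, displacements vanish on $\Sigma\neq\emptyset$, so $N$ is trivial. Let $S=\T^2$. We first show that every $f\in N$ is a translation. We use the notation of (\ref{tor}).

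Suppose that $N_0$ is non-trivial. It consists of horizontal translations $T_t$. The corresponding numbers $t$ form a group invariant under multiplication by $\lambda^{\pm1}$, hence dense in $\R$. For each of them, $\tilde fT_t\tilde f^{-1}=T_{t'}$ for some $t'$. Taking powers and using that $\psi$ is bounded, we get $t'=t$. So $\psi$ is constant on leaves, and therefore constant.

Suppose that $N_0$ is trivial, so that $N$ is abelian. The map $f_n=h^{-n}fh^n$ lifts to
\[
(u,s)\mapsto(u+\lambda^{-n}\psi\circ h^n,\ s+\lambda^n\sigma).
\]
This lift commutes with $\tilde f$, because the commutator is a horizontal lattice vector. Let $z_n=h^{-n}(0,\sigma)\in\T^2$. Comparing $u$-coordinates gives $\psi(x+z_n)-\psi(x)\to0$. So $\psi$ is invariant under the closed subgroup generated by the limit points of $(z_n)$. This subgroup is $h$-invariant, so it is either $\T^2$ or finite.

In the first case $\psi$ is constant. In the second, $z_0$ lies on the unstable leaf of a periodic point $z$, of period $m$ say. Then all the points $z_{jm}$ lie on that leaf, so $f_{jm}f^{-1}\in N_0$ and $f_{jm}=f$. As $j\to\infty$, the maps $f_{jm}$ converge to the translation by $z$. So $f$ is that translation.

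Thus $G_1$ is affine and metabelian. Any element of $G$ conjugates some power of $h$ into $G_1$. A homeomorphism of the torus that conjugates two hyperbolic affine maps is affine \cite{ap}, so $G$ is affine.
\end{proof}

We are left with showing that displacements are constant.

\section{The orientable case}\label{ori}

From now on $\F^u$ is oriented, $h$ preserves its orientation, and $f\neq\id$ is leafwise. We put
\[
f_n=h^{-n}fh^n,\qquad L=\langle f_n:n\in\Z\rangle,\qquad D=\max|\psi_f|.
\]
By (\ref{coc}), $\max|\psi_{f_n}|=\lambda^{-n}D$. We say that $L$ is \emph{signed} if no displacement $\psi_a$, $a\in L$, takes both a positive and a negative value.

\subsection{Signed groups}

Assume that $L$ is signed. Then $a\leq b\iff\psi_a\leq\psi_b$ is a total order on $L$. It is invariant under left and right multiplication and under conjugation by $h$. Replacing $f$ by its inverse if necessary, we assume $f>\id$. Comparing maxima shows that $f_1<f$. Define $\kappa\in[1,\infty]$ by
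\[
\kappa^{-1}=\sup\{p/q:\ p\geq0,\ q\geq1,\ f^p\leq f_1^q\}.
\]
Then $f^p\leq f_1^q$ if $p/q<\kappa^{-1}$, and $f_1^q<f^p$ if $p/q>\kappa^{-1}$.

Suppose that $\kappa<\infty$. Then every element of $L$ lies between two powers of $f$. By H\"older's theorem, applied modulo the elements that are infinitesimal with respect to $f$, there is a unique non-decreasing homomorphism $\tau:L\to\R$ with $\tau(f)=1$. Uniqueness gives $\tau(h^{-1}ah)=\tau(a)/\kappa$, so $\tau(f_n)=\kappa^{-n}$.

If $\tau(a)=0$, then $a^{\pm1}<f_n$ for all $n$, and so $\psi_a=0$. Hence $\tau$ is injective and the order is Archimedean. In particular, all non-trivial elements of $L$ have the same fixed points.

\begin{lema}\label{slow}
If $L$ is signed and $\kappa\leq\lambda$, then $\psi_f$ is constant.
\end{lema}

\begin{proof}
We have $f\leq f_n^q$ for $q=\lceil\kappa^n\rceil$, so $D\leq(\kappa^n+1)\lambda^{-n}D$ for all $n\geq0$. Thus $\kappa=\lambda$.

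If $\lambda^{-n-1}<\tau(a)\leq\lambda^{-n}$ with $n\in\Z$, then $a\leq f_n$ and $\psi_a\leq D\lambda\tau(a)$. So
\[
\rho=\sup\{\psi_a(x)/\tau(a):\ a>\id,\ x\in S\}
\]
is finite and positive. Put $\Delta_a=\rho\,\tau(a)-\psi_a$. This function is non-negative for $a\geq\id$, and
\[
\Delta_{ab}=\Delta_a\circ b+\Delta_b,\qquad \Delta_{hah^{-1}}\circ h=\lambda\Delta_a .
\]
Suppose that $\Delta_f\geq c>0$ on some box. Choose $R$ such that every regular unstable segment of flat length $R$ contains a plaque of this box.

Let $b>\id$ and let $x$ be regular. For each $n$, some power of $f_n$ exceeds $b$, so the $f_n$-orbit of $x$ runs through $[x,bx]$ in steps of length at most $\lambda^{-n}D$. Hence the $L$-orbit of $x$ is dense in $[x,bx]$. We can therefore choose points $z_1,\dots,z_j$ of this orbit, all lying in the box, with
\[
x\leq z_1<fz_1\leq z_2<\dots<fz_j\leq bx,\qquad j\geq\frac{\psi_b(x)}{R+D}-1 .
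\]
This gives a factorization $b=a_jfa_{j-1}\cdots a_1fa_0$ with all $a_i\geq\id$, in which the letters $f$ are applied at the points $z_i$. Therefore $\Delta_b(x)\geq jc$.

Apply this to $h^nbh^{-n}$ and $h^nx$, divide by $\lambda^n$, and let $n\to\infty$. We obtain $\Delta_b(x)\geq c'\psi_b(x)$, with $c'=c/(R+D)$. By continuity, $(1+c')\psi_b\leq\rho\,\tau(b)$ on all of $S$, for every $b>\id$. This contradicts the definition of $\rho$. So $\Delta_f=0$, that is, $\psi_f=\rho$.
\end{proof}

For the rest of this section, $h$ is as in Section \ref{af}, and $f$ belongs to $\diff^{1+}(\T^2)$ or $\diff^{1+}(S,h)$. We fix an exponent $\alpha$ that works for both $f$ and $h$, and hence for all of $L$.

\begin{lema}\label{fast}
If $L$ is signed, then $\kappa\leq\lambda$.
\end{lema}

\begin{proof}
For $a\geq\id$, let $\varphi_a(y)$ be the arc length of $[y,ay]$. It is a continuous function on $S$. In the arc length coordinate of a regular leaf, $\varphi_a(t)=a(t)-t$ is non-negative, and its derivative is uniformly continuous, uniformly over the leaves. So $a'(y)\to1$ as $\varphi_a(y)\to0$. It follows that, for fixed $p$, we have $\varphi_{a^p}(y)=(p+o(1))\varphi_a(y)$ as $\varphi_a(y)\to0$. Comparing powers of $f$ and $f_1$, we get
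\begin{equation}\label{ratio}
\varphi_{f_1}(y)=(\kappa^{-1}+o(1))\,\varphi_f(y)\qquad\text{as }\varphi_f(y)\to0,
\end{equation}
uniformly in $y$.

Suppose that $\kappa=\infty$. Then $f$ has a fixed point, since otherwise a power of $f_1$ would exceed $f$. As $h[y,f_1y]=[hy,fhy]$, equation (\ref{ratio}) gives $\varphi_f(hy)\leq\varphi_f(y)/2$ on a non-empty open set $\{\varphi_f<\eta\}$. The forward orbits of its points accumulate only on $\fix(f)\neq S$. This contradicts Lemma \ref{pap} item 3.

Suppose that $\lambda<\kappa<\infty$. Choose a non-empty open set $V$ whose closure misses $\fix(f)$, and let $\beta$ be given by Lemma \ref{smooth} item 3. Fix $0<\epsilon<\beta$. Take $\eta>0$ so small that, whenever $z$ is regular, $k\geq0$ and $y=h^kz$ satisfies $0<\varphi_f(y)<\eta$, we have
\begin{equation}\label{good}
[y,fy]\cap V=\emptyset\qquad\text{and}\qquad\varphi_{f_{k+1}}(z)\geq e^{-\epsilon}\kappa^{-1}\varphi_{f_k}(z).
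\end{equation}
The second condition follows from (\ref{ratio}) and Lemma \ref{smooth} item 1, because $h^k$ sends $[z,f_{k+1}z]\subset[z,f_kz]$ to $[y,f_1y]\subset[y,fy]$.

Let $x$ be a regular point not fixed by $f$, and put
\[
I=[x,fx],\qquad P_n=\{f_n^jx:\ 0\leq j<\lfloor\kappa^n\rfloor\}.
\]
The segments $J_z=[z,f_nz]$, $z\in P_n$, lie in $I$ and have disjoint interiors. Call $z\in P_n$ \emph{bad at time $k$} if $\varphi_f(h^kz)\geq\eta$.

Let $0\leq k\leq n$. The set $h^kP_n$ is part of an orbit of $f_{n-k}$, and it lies in a segment of flat length $O(\lambda^k)$. If $y=h^kz$ with $z$ bad at time $k$, then $[y,fy]$ has flat length bounded below in terms of $\eta$, and it contains at most $\kappa^{n-k}+1$ points of that orbit. So at most $C\lambda^k\kappa^{n-k}$ points are bad at time $k$, with $C$ independent of $k$ and $n$. Since $\lambda<\kappa$, there is $n_0$ such that, for all large $n$, at least $\kappa^n/2$ points of $P_n$ are bad at no time $k\in[n_0,n]$.

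Let $z$ be such a point. The function $\varphi_{f_{n_0}}$ is bounded below on $I$, so (\ref{good}) shows that $J_z$ has length at least $c(e^\epsilon\kappa)^{-n}$, with $c>0$ independent of $n$ and $z$. Also $h^kJ_z\subset[h^kz,fh^kz]$ misses $V$ for $n_0\leq k\leq n$. The union of these segments has length at least $\frac c2e^{-\epsilon n}$. For large $n$ this contradicts Lemma \ref{smooth} item 3.
\end{proof}

\subsection{Displacements that change sign}

For a regular point $x$ and $a\in L$, put $a_x=\xi_x^{-1}a\,\xi_x$. The maps $a_x$ form a subgroup $\Gamma_x$ of $\diff_+^{1+\alpha}(\R)$, which is a quotient of $L$. Put
\[
d_a(x)=a_x(0),\qquad s_a(x)=a_x'(0).
\]
Both functions are defined and continuous on $S\setminus\Sigma$. (For $g\geq2$ they are $\psi_a$ and the derivative of $a$ along the leaves.) The function $d_a$ has the sign of $\psi_a$, and the \emph{slope} $s_a$ takes values in a compact subset of $(0,\infty)$. The distortion $\delta(a_x,[-1,1])$ is bounded independently of $x$.

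\begin{lema}\label{zoom}
Let $a\in L$, let $\Omega\subset\R\times(0,\infty)$ be compact, and let $B$ be a box. Suppose that, for all large $n$, every stable plaque of $B$ contains a point $y$ with
\[
(\mu_n(y)d_a(y),\ s_a(y))\in\Omega .
\]
Then, for a residual set of regular points $x$, the group $\Gamma_x$ has a limit $t\mapsto\omega_1+\omega_2t$ with $(\omega_1,\omega_2)\in\Omega$.
\end{lema}

\begin{proof}
Let $O_j$ be the set of $x\notin\Sigma$ such that, for some $n\geq j$, the value of $(\mu_nd_a,s_a)$ at $h^{-n}x$ is at distance less than $1/j$ from $\Omega$. This set is open. If $U$ is open and non-empty, then $h^{-n}U$ contains a stable plaque of $B$ for large $n$, by Lemma \ref{pap} item 2. So $O_j$ is dense.

Let $x$ be a regular point of $\bigcap_jO_j$, and put $y=h^{-n}x$. By Lemma \ref{smooth} item 2,
\[
(h^nah^{-n})_x(t)=\mu_n(y)\,a_y\big(t/\mu_n(y)\big).
\]
At $t=0$ this map has value $\mu_n(y)d_a(y)$ and derivative $s_a(y)$. Its distortion on a fixed interval is $O(\mu_n(y)^{-\alpha})$, which tends to zero. A suitable subsequence gives the required limit.
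\end{proof}

\begin{lema}\label{sign}
If $L$ is amenable, then it is signed.
\end{lema}

\begin{proof}
Suppose that $\psi_a$ takes both signs. Regular stable leaves are dense, so there is a stable segment in $S\setminus\Sigma$ at whose endpoints $\psi_a$ has opposite signs. Thicken it to a box $B$ such that $\psi_a$ is negative on one horizontal side and positive on the other.

\medskip
\emph{Step 1: for generic $x$, all translations are limits of $\Gamma_x$.} Let $\omega$ be rational. For large $n$, the continuous function $\mu_nd_a$ takes the value $\omega$ on every stable plaque of $B$. By Lemma \ref{zoom}, for generic $x$ and every rational $\omega$, some limit of $\Gamma_x$ sends $0$ to $\omega$.

If all the limits have slope $1$, we are done, since they form a closed group. Otherwise there is a limit of slope different from $1$. Its fixed point is not fixed by all the limits, so some commutator is a non-trivial translation. The conjugates of this translation generate a dense group of translations.

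\medskip
\emph{Step 2: some $b\in L$ has a fixed point in $S\setminus\Sigma$ with slope greater than $1$.} Take $x$ as in Step 1. The leaf of $x$ is dense, so $a_x(t)-t$ takes both signs, and $a_x'(t_0)\neq1$ for some $t_0$. Compose $a_x$ with an element of $\Gamma_x$ that is $C^1$-close, near $a_x(t_0)$, to the translation by $t_0-a_x(t_0)$. The composition has a fixed point near $t_0$ with derivative different from $1$. Take this element or its inverse.

\medskip
\emph{Step 3: for generic $x$, some limit of $\Gamma_x$ has slope greater than $1$.} The fixed point of Step 2 persists on nearby unstable plaques. This gives a compact arc $\ell\subset\fix(b)\setminus\Sigma$ on which $s_b>1$.

We claim that $b$ and $\ell$ can be chosen so that $\ell$ is not a stable segment. If it is one, then $h^{-n}\ell$ contains a stable plaque $P$ of $B$ for large $n$. The arc $a(P)$ is fixed pointwise by $ah^{-n}bh^na^{-1}$. The slope is still greater than $1$, since the derivative at a fixed point is a conjugacy invariant. Along $P$, the $u$-coordinate of $a(y)$ varies as $\psi_a(y)$ does, and $\psi_a$ is not constant on $P$. So $a(P)$ is not a stable segment, which proves the claim.

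An arc that is not a stable segment meets every stable plaque of some box. We apply Lemma \ref{zoom} to $b$ and that box, with $\Omega=\{0\}\times s_b(\ell)$.

\medskip
Finally, take $x$ generic for both Step 1 and Step 3. The group $\Gamma_x$ is amenable, so $a_x$ is affine by Theorem \ref{line}. But every long segment of the leaf of $x$ meets both $\{\psi_a>0\}$ and $\{\psi_a<0\}$. So $a_x$ has infinitely many fixed points and is not the identity, a contradiction.
\end{proof}

Lemmas \ref{sign}, \ref{fast} and \ref{slow} together give the following.

\begin{prop}\label{const}
Let $h$ be as in Section \ref{af}, and let $f$ be a leafwise element of $\diff^{1+}(\T^2)$ or $\diff^{1+}(S,h)$. If the conjugates $h^{-n}fh^n$, $n\in\Z$, generate an amenable group, then $\psi_f$ is constant.
\end{prop}

We can now prove Theorem \ref{main}.

\begin{proof}
An amenable group has no non-abelian free subgroup, so Section \ref{act} applies to $G$. For $f\in N_0$, the group $L$ is isomorphic to a subgroup of $G$, hence amenable. By Proposition \ref{const}, every element of $N_0$ has constant displacement. Proposition \ref{red} gives both statements.
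\end{proof}

\section{The conservative case}

We return to the setting at the beginning of Section \ref{ori}, with no differentiability. We assume instead that each element of $L$ preserves a probability measure of full support.

\begin{lema}\label{c1}
The group $L$ is signed.
\end{lema}

\begin{proof}
Suppose that $\psi_a$ takes both signs. By Lemma \ref{pap} item 2, there is $R$ such that every regular unstable segment of length $R$ contains a fixed point of $a$. The $a$-orbit of a regular point is then monotone and stays in a segment of length $R$. So
\[
\sum_{j=0}^{n-1}|\psi_a(a^jx)|\leq R\qquad\text{for all }n.
\]
By continuity this holds for every $x\in S$. Integrating against an $a$-invariant probability $\nu$ of full support gives $n\int|\psi_a|\,d\nu\leq R$ for all $n$. Hence $\psi_a=0$, a contradiction.
\end{proof}

\begin{lema}\label{c2}
We have $\kappa\leq\lambda$.
\end{lema}

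\begin{proof}
Otherwise choose positive integers $p,q$ with $\lambda<q/p<\kappa$. Then $f_1^q<f^p$. Conjugating by powers of $h$ and iterating, we get $f^{q^n}\leq f_{-n}^{\,p^n}$. So the displacement of $f^{q^n}$ is at most $p^n\lambda^nD$. Integrating against an $f$-invariant probability $\nu$ of full support gives
\[
q^n\int\psi_f\,d\nu\leq p^n\lambda^nD .
\]
The integral is positive, so this fails for large $n$.
\end{proof}

We can now prove Theorem \ref{cons}.

\begin{proof}
Section \ref{act} applies to $G$. The elements of $N_0$ are isotopic to the identity, so each of them preserves a probability measure of full support. By Lemmas \ref{c1}, \ref{c2} and \ref{slow}, they have constant displacement. We conclude by Proposition \ref{red}.
\end{proof}

\begin{cor}\label{bs}
Let $h$ be a (pseudo)-Anosov homeomorphism of $S$, and suppose that $hfh^{-1}=f^n$ with $n\geq2$. If $f$ preserves a probability measure of full support, then $f$ has finite order.
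\end{cor}

\begin{proof}
Some power of $f$ is isotopic to the identity (Proposition 1.1 in \cite{agx}), and we replace $f$ by that power. The elements of $\langle f,h\rangle$ isotopic to the identity are then conjugates of powers of $f$, so Theorem \ref{cons} applies to this solvable group. If the group is virtually cyclic, then $f$ has finite order because it is conjugate to $f^n$. Otherwise $S=\T^2$ and, in flat coordinates, $f$ is the translation by a vector $v$ with $(h-n)v\in\Z^2$. Since $n$ is not an eigenvalue of $h$, the vector $v$ is rational.
\end{proof}

\end{document}
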